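\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\wt}{\widetilde}
\newcommand{\ba}{\bar a}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\exc}{exc}

\title{Area-minimizing surfaces bounded by straight lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the properly embedded, oriented, area-minimizing surfaces in $\R^3$ whose boundary is a straight line, with no hypothesis on their topology or area growth. Besides the half-plane and the halves of the Enneper surface and of the helicoid, there is exactly one further family, formed by halves of Thomsen's surfaces. This family disproves a conjecture on stable surfaces bounded by a line. The classification comes from a structure theorem: a nonflat area-minimizing surface bounded by finitely many parallel lines is either a graph or half of a periodic {\it parking garage}.
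\end{abstract}

\section{Introduction.}

This paper solves the Bernstein problem for area-minimizing surfaces in $\R^3$ whose boundary is a straight line. Throughout, $\Sigma$ denotes a connected, oriented, smooth, properly embedded surface with boundary. We write $\Sigma^\circ$ for its interior and $\nu=(\nu_1,\nu_2,\nu_3)$ for its unit normal. We call $\Sigma$ {\it area-minimizing} if adding a compactly supported integral cycle to it never decreases mass. By the boundary regularity theory of Hardt and Simon~\cite{hs}, smoothness is a natural assumption.

\begin{theorem}[Classification]\label{main}
A surface $\Sigma$ whose boundary is a straight line is area-minimizing if and only if it is similar to one of the following.
\begin{enumerate}
\item A half-plane.
\item One of the halves into which the Enneper surface is divided by a straight line that it contains.
\item For some $b\in[0,1)$, the image $\Sigma_b$ of $\R\times[0,\infty)$ under
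\begin{equation}\label{thomsen}
X_b(s,t)=\bigl(\sinh t\cos s-bt,\ \sqrt{1-b^2}\,\sinh t\sin s,\ s-b\cosh t\sin s\bigr).
\end{equation}
\end{enumerate}
The surfaces $\Sigma_b$ are pairwise nonsimilar, and $\Sigma_0$ is half of a helicoid.
\end{theorem}

White~\cite{wh} proved that half of the Enneper surface minimizes area. He conjectured that it is the only nonflat example with quadratic area growth. P\'erez~\cite{pe} proved this, even for stable surfaces, and his theorem is the closest earlier result that we know. Edelen and Wang~\cite{ew} have a related theorem for graphs over convex domains.

Without a growth hypothesis the half-helicoid also appears. It has been conjectured that these three surfaces are the only complete, embedded, stable minimal surfaces bounded by a line; see the open problems in~\cite{mp}. Theorem~\ref{main} shows that this is false, and it gives the correct list in the area-minimizing case. Formula (\ref{thomsen}), for all real $t$, describes classical surfaces found by Thomsen~\cite{th}. We are not aware of an earlier observation that their halves are embedded and area-minimizing.

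We deduce Theorem~\ref{main} from the following description, which allows several boundary lines.

\begin{theorem}[Structure Theorem]\label{structure}
Let $\Sigma$ be an area-minimizing surface whose boundary consists of $p\geq1$ vertical lines.
\begin{enumerate}
\item For every ball $\B$ of radius $R$ there is a unit vector $n$ such that
\[
\int_{\Sigma\cap\B}|\nu-n|^2\leq CR^2,
\]
where $C$ depends only on $p$.
\end{enumerate}
Moreover, exactly one of the following holds.
\begin{enumerate}\setcounter{enumi}{1}
\item $\Sigma$ lies in a vertical plane.
\item $\Sigma^\circ$ is a graph over a domain of the horizontal plane.
\item $\Sigma$ is a half parking garage (Definition~\ref{garage}). In particular, it is invariant under a nontrivial vertical translation.
\end{enumerate}
\end{theorem}

Our notion of a parking garage comes from the work of Meeks, P\'erez and Ros on the local picture on the scale of topology~\cite{mpr}. They examine a surface at the extremal scale on which it is still simple. When it has many sheets there, they describe it as a parking garage, that is, as a stack of almost parallel levels joined along columns. They also show that garages with finitely many columns are recurrent.

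Here the boundary lines are the columns. We cut $\Sigma$ into levels, and we examine each level at the largest scale on which the columns hardly affect it. This gives item~1, which says that however many levels meet a ball, their total deviation from a family of parallel planes is bounded. Recurrence then forces the distance between consecutive levels to be constant. We do not apply the main theorem of~\cite{mpr} itself, since $\Sigma$ has boundary. Indeed, the columns in that theorem are orthogonal to the levels, and ours need not be.

The paper is organized as follows. Section~\ref{prel} contains two lemmas on sets that almost minimize perimeter. In Section~\ref{garages} we discuss half parking garages and the examples $\Sigma_b$. Section~\ref{proof} proves Theorem~\ref{structure}, and Section~\ref{appl} applies it to surfaces bounded by one line.

\section{Preliminaries.}\label{prel}

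Let $\B(R)$ be the open ball of radius $R$ centered at the origin. For sets of finite perimeter we refer to~\cite{ma}. If $E$ is such a set, $\partial^*E$ is its reduced boundary and $\nu_E$ is its inner normal. The {\it deviation} and the {\it excess} of $E$ in a ball $\B$ are
\begin{align*}
\dev(E,\B)&=\Per(E,\B)-\inf\{\Per(G,\B): G\triangle E\Subset\B\},\\
\exc(E,\B)&=\min_{|n|=1}\int_{\partial^*E\cap\B}|\nu_E-n|^2=2\bigl(\Per(E,\B)-|D\chi_E(\B)|\bigr).
\end{align*}
Removing a ball from $E$ shows that $\Per(E,\B(R))\leq4\pi R^2+\dev(E,\B(R))$.

The next lemma is a form of De Giorgi's excess decay; compare Tamanini~\cite{ta}. We include a proof.

\begin{lemma}\label{flat}
Suppose that $\dev(E,\B(2^i))\leq4^ia(i)$ for all integers $i\geq0$, where $0\leq a(i)\leq\Lambda$. Put
\[
\ba(i)=\sum_{j\geq i}2^{i-j}a(j).
\]
For each $i\geq0$ there is a half-space $\Pi=\{x\cdot n>t\}$, with $|n|=1$, that has the following properties. Here $R=2^i$ and $C=C(\Lambda)$.
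\begin{enumerate}
\item $\int_{\partial^*E\cap\B(4R)}|\nu_E-n|^2\leq CR^2\,\ba(i)$.
\item $\Vol\bigl((E\triangle\Pi)\cap\B(2R)\bigr)\leq CR^3\sqrt{\ba(i)}$.
\item Let $Y$ be a plane whose unit normal $e$ satisfies $|e\cdot n|\leq\frac12$. In $Y\cap\B(R)$, the trace of $E$ from either side differs from $\Pi$ on a set of area at most $CR^2\sqrt{\ba(i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\ba(i+1)\leq2\ba(i)$ and that $\omega(i)=4^{-i}\exc(E,\B(2^i))$ is bounded. We claim that for some fixed integer $J$,
\begin{equation}\label{decay}
\omega(i)\leq2^{-J-1}\omega(i+J)+C\ba(i).
\end{equation}
Iteration then gives $\omega(i)\leq C\ba(i)$, and item~1 follows.

To prove (\ref{decay}), put $\alpha=2^{-J}$ and rescale so that $2^{i+J}$ becomes $1$. We may assume that $\ba(i)$ is small in terms of $\alpha$, since otherwise (\ref{decay}) is trivial. Let $\psi=\dev(E,\B(2))\leq C_\alpha\ba(i)$. Let $F$ minimize
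\[
\Per(F,\B(2))+\Vol(F\triangle E)
\]
among the sets that agree with $E$ outside $\B(1)$. Then $\Vol(F\triangle E)\leq\psi$ and $\dev(F,\B(2))\leq\psi$.

Along any sequence with $\ba(i)\to0$, the sets $E$ subconverge to a locally perimeter-minimizing subset of $\R^3$. Such a set is empty, the whole space or a half-space. The sets $F$ have the same limit. In $\B(1)$ they minimize perimeter up to a volume term, so their boundaries converge in $C^1$ in the interior \cite[Chapter 26]{ma}.

We may therefore assume that either $\partial F$ misses $\B(2\alpha)$, or $\partial F\cap\B(\frac12)$ is the graph of a function $u$ with $|\nabla u|\leq\alpha^2$. In the second case we take the base plane through the origin and orthogonal to the vector that realizes $\exc(F,\B(\frac12))$. Let $D$ be the disk of radius $\frac14$ in this plane, and let $u_0$ be the harmonic function on $D$ with the boundary values of $u$. Comparing the areas of the two graphs gives
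\[
\int_D|\nabla(u-u_0)|^2\leq2\psi+\alpha^4\int_D|\nabla u|^2 .
\]
The integral of $|\nabla u_0-\nabla u_0(0)|^2$ over the disk of radius $2\alpha$ is at most $C\alpha^4\int_D|\nabla u|^2$. Hence in both cases, with an absolute constant $C$,
\[
\exc(F,\B(2\alpha))\leq C\psi+C\alpha^4\exc(F,\B(\tfrac12)).
\]

Choose $r\in(\alpha,2\alpha)$ and $r'\in(\frac12,1)$ so that $E\triangle F$ meets the spheres of these radii in sets of area at most $C\psi/\alpha$. Exchanging $E$ and $F$ inside these spheres, we obtain
\[
\exc(E,\B(r))\leq\exc(F,\B(r))+C\psi/\alpha,\qquad
\exc(F,\B(r'))\leq\exc(E,\B(r'))+C\psi/\alpha.
\]
Thus $\omega(i)\leq C\alpha^2\omega(i+J)+C_\alpha\ba(i)$, which is (\ref{decay}) when $\alpha$ is small.

Next we prove item~2. Consider the cylinder with axis $n$ circumscribed about $\B(2R)$. Let $f(s)$ be the fraction of its slice $x\cdot n=s$ that is occupied by $E$. By item~1 and the Poincar\'e inequality on the slices, $\chi_E$ is within $CR^3\sqrt{\ba(i)}$ of $f(x\cdot n)$ in $L^1$. The negative variation of $f$ is at most $C\ba(i)$, so the same estimate holds with a nondecreasing function $\wt f$ in place of $f$. Choose $\Pi$ to agree almost everywhere in the cylinder with $\{\wt f(x\cdot n)>\frac12\}$.

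For item~3, choose a unit vector $\xi\perp n$ that points to the given side of $Y$ and has $|\xi\cdot e|\geq\frac12$. The function $\chi_\Pi$ is constant on the segments $\{y+s\xi:0<s<R\}$, for $y\in Y\cap\B(R)$. Integrating along them bounds the area in question by
\[
CR^{-1}\Vol\bigl((E\triangle\Pi)\cap\B(2R)\bigr)+C\int_{\partial^*E\cap\B(2R)}|\nu_E\cdot\xi|.
\]
Items 1 and 2 finish the proof.
\end{proof}

\begin{lemma}\label{small}
There are absolute constants $\delta\in(0,1)$ and $C$ such that, if $E$ or its complement has volume less than $\delta$ in $\B(\frac12)$, then $\Per(E,\B(\frac14))\leq C\dev(E,\B(1))$.
\end{lemma}

\begin{proof}
We may suppose that $E$ has small volume. Let $m(r)=\Vol(E\cap\B(r))$ and $\psi=\dev(E,\B(1))$. For almost every $r<1$ we have $\Per(E,\B(r))\leq m'(r)+\psi$. The isoperimetric inequality then gives $c\,m^{2/3}\leq2m'+\psi$.

If $c\,m^{2/3}>2\psi$ on $[\frac38,\frac12]$, integration bounds $m(\frac12)$ from below by an absolute constant. This is impossible for small $\delta$. Hence $m(\frac38)\leq m(\frac38)^{2/3}\leq C\psi$, and so $m'(r)\leq C\psi$ for a set of $r\in(\frac14,\frac38)$ of positive measure.
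\end{proof}

We will also use the following result.

\begin{theorem}[P\'erez~\cite{pe}]\label{perez}
A properly embedded, oriented, stable minimal surface in $\R^3$ whose boundary is a straight line, and whose area in extrinsic balls grows quadratically, is a half-plane or half of the Enneper surface.
\end{theorem}

\section{Half parking garages.}\label{garages}

Fix distinct points $q_1,\dots,q_p\in\C=\R^2$ and signs $\varepsilon_1,\dots,\varepsilon_p$. Put $U=\C-\{q_1,\dots,q_p\}$. As in \cite[Section 3]{mpr}, consider the homomorphism $\mu\colon H_1(U)\to\Z$ that takes the value $\varepsilon_j$ on a small loop around $q_j$. The cyclic cover associated to its kernel is
\[
\wt U=\Bigl\{(x,\zeta)\in U\times\C:\ e^\zeta=\prod_j(x-q_j)^{\varepsilon_j}\Bigr\}.
\]
We give $\wt U$ the flat metric lifted from $U$.

\begin{definition}\label{garage}
A properly embedded minimal surface bounded by the lines $\{q_j\}\times\R$ is a {\it half parking garage} if its interior is the image in $U\times\R$ of the graph of a smooth function $h\colon\wt U\to\R$ such that $h\circ T=h+\tau$. Here $T$ generates the deck group and $\tau>0$ is a constant.
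\end{definition}

The next lemma is the version that we need of the recurrence of parking garages.

\begin{lemma}\label{recurrent}
Given a compact set $K\subset\wt U$, there are compactly supported Lipschitz functions $\varphi$ on $\wt U$ that equal $1$ on $K$ and have arbitrarily small Dirichlet integral.
\end{lemma}

\begin{proof}
The holomorphic function $\zeta$ takes each value at most $p$ times. So if $\eta_1$ is a logarithmic cutoff on $\C$, then $\eta_1(\zeta)$ has small Dirichlet integral on $\wt U$. Its support stays away from the points $q_j$ and has a bounded number of points over each $x$. Now take $\varphi=\eta_1(\zeta)\eta_2(x)$, where $\eta_2$ is a second logarithmic cutoff with sufficiently small Dirichlet integral.
\end{proof}

\begin{lemma}\label{calibration}
Every half parking garage is area-minimizing.
\end{lemma}

\begin{proof}
Since $\nabla h$ is invariant under $T$, the field $\xi=(-\nabla h,1)/\sqrt{1+|\nabla h|^2}$ is defined on $U\times\R$. It has unit length, is divergence-free and is normal to the surface. Being bounded, it is divergence-free across the lines in the sense of distributions.

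The mollifications of $\xi$ have length at most one and have zero flux through every compactly supported cycle. Their flux through a bounded piece of the surface converges to the area of that piece. The lemma follows.
\end{proof}

\subsection{The examples $\Sigma_b$.}

\begin{proposition}\label{examples}
For each $b\in[0,1)$, the surface $\Sigma_b$ is a half parking garage bounded by the $x_3$-axis. These surfaces are pairwise nonsimilar.
\end{proposition}

\begin{proof}
Put $\beta=\sqrt{1-b^2}$. The coordinates of $X_b$ are harmonic, and a direct computation gives
\[
\partial_sX_b\cdot\partial_tX_b=0,\qquad|\partial_sX_b|=|\partial_tX_b|=\cosh t-b\cos s>0.
\]
So $X_b$ is a minimal immersion. The map $X_b(s,0)=(0,0,s-b\sin s)$ is a diffeomorphism onto the $x_3$-axis.

For $t>0$, the horizontal part of $X_b$ has Jacobian
\[
\frac{\partial(x_1,x_2)}{\partial(t,s)}=\beta\sinh t\,(\cosh t-b\cos s)>0.
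\]
For fixed $t$ it runs once along an ellipse, which surrounds the origin because $\sinh t>bt$. These ellipses shrink to the origin as $t\to0$ and leave every compact set as $t\to\infty$. Hence the horizontal part is a covering of degree one from $(\R/2\pi\Z)\times(0,\infty)$ onto $\R^2-\{0\}$.

Since $X_b(s+2\pi,t)=X_b(s,t)+(0,0,2\pi)$, it follows that $\Sigma_b$ is properly embedded and is a half parking garage. As $t\to\infty$ its normal tends to $\pm(0,b,\beta)$. Thus the limiting angle between the levels and the boundary line determines $b$.
\end{proof}

\section{The proof of Theorem~\ref{structure}.}\label{proof}

In this section $\Sigma$ is area-minimizing and is bounded by the lines $L_j=\{q_j\}\times\R$, $j=1,\dots,p$.

\subsection{The levels of $\Sigma$.}\label{levels}

Choose pairwise disjoint, parallel vertical half-planes with edges $L_1,\dots,L_p$. Let $H$ be their union and let $e$ be a unit vector normal to them. For all but countably many directions of the half-planes, they are indeed disjoint and $\Area(H\cap\Sigma)=0$. We only consider such $H$.

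Orient $H$, with unit normal $\nu_H=\pm e$, so that $\Sigma+H$ is a cycle. Then there is an integer-valued function $v\in BV_{\rm loc}(\R^3)$ that increases by one across $\Sigma$ in the direction $\nu$, increases by one across $H$ in the direction $\nu_H$, and is otherwise locally constant. Put
\[
E_k=\{v\geq k\},\qquad\Sigma_k=\Sigma\cap\partial^*E_k,\qquad H_k=H\cap\partial^*E_k .
\]
Up to null sets, the {\it levels} $\Sigma_k$ partition $\Sigma$ and the sets $H_k$ partition $H$. Also $\nu_{E_k}=\nu$ on $\Sigma_k$. For every ball $\B$ we have
\begin{equation}\label{deviation}
\dev(E_k,\B)\leq2\Area(H_k\cap\B).
\end{equation}
To see this, let $G\triangle E_k\Subset\B$ and add to $\Sigma$ the cycle that corresponds to $D\chi_G-D\chi_{E_k}$. Minimality gives
\[
\Area(\Sigma_k\cap\B)\leq\Per(G,\B)+\Area(H_k\cap\B),
\]
and (\ref{deviation}) follows.

\subsection{The proof of item 1.}

By translating and rescaling, it suffices to treat the ball $\B(\frac14)$. All constants below depend only on $p$. Put
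\[
\mathcal A=\Area(\Sigma\cap\B(\tfrac14)),\qquad\mathcal N=\int_{\Sigma\cap\B(1/4)}\nu .
\]
We may assume that $\mathcal A$ exceeds a large constant, since otherwise there is nothing to prove. Choose $H$ so that $|e\cdot\mathcal N|\leq\mathcal A/20$. This will make $H$ transverse to the levels.

Let $a_k(i)=2\cdot4^{-i}\Area(H_k\cap\B(2^i))$, define $\ba_k(i)$ as in Lemma~\ref{flat}, and put $A_k=\ba_k(0)$. Then
\begin{equation}\label{sums}
\sum_ka_k(i)\leq2\pi p,\qquad\sum_k\ba_k(i)\leq4\pi p,\qquad\ba_k(i)\leq2^iA_k .
\end{equation}
By (\ref{deviation}), Lemma~\ref{flat} applies to each $E_k$. It gives half-spaces $\Pi_k(i)=\{x\cdot n_k(i)>t_k(i)\}$.

Let $\mathcal K$ be the set of $k$ for which both $E_k$ and its complement have volume at least $\delta$ in $\B(\frac12)$. It is finite, by the relative isoperimetric inequality. For $m\geq m_0$, where $m_0$ is a large constant to be chosen, put
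\[
\mathcal F_m=\{k\in\mathcal K:A_k\leq4^{-m}\}.
\]
These are the levels that the columns hardly affect up to scale $2^m$. By (\ref{sums}),
\begin{equation}\label{count}
\#(\mathcal K-\mathcal F_m)\leq4\pi p\,4^m .
\end{equation}

By Lemma~\ref{small}, the levels with $k\notin\mathcal K$ have bounded total area in $\B(\frac14)$. By (\ref{count}), so do those with $k\in\mathcal K-\mathcal F_{m_0}$. Applying item~1 of Lemma~\ref{flat} to the other levels, we get for every unit vector $n$
\begin{equation}\label{reduction}
\int_{\Sigma\cap\B(1/4)}|\nu-n|^2\leq C(m_0)+2\sum_{k\in\mathcal F_{m_0}}|n_k(0)-n|^2\Area(\Sigma_k\cap\B(\tfrac14)).
\end{equation}
Each area in this sum is bounded. Since $\mathcal A$ is large, so is $N=\#\mathcal F_{m_0}$.

Define $D_k(i)=\sum_{j\leq i}\sqrt{\ba_k(j)}$. If $k\in\mathcal F_m$ and $i\leq3m/2$, then (\ref{sums}) gives
\begin{equation}\label{Dbound}
D_k(i)\leq C2^{i/2-m}\leq C2^{-m/4}.
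\end{equation}

\begin{lemma}\label{drift}
Suppose that $m_0$ is large, $k,l\in\mathcal F_m$ and $0\leq i\leq3m/2$. Then
\begin{gather}
|n_k(i)-n_k(0)|\leq CD_k(i),\qquad|t_k(i)|\leq\tfrac12+C2^iD_k(i),\label{drift1}\\
|n_k(i)-n_l(i)|\leq C\bigl(2^{-i}+D_k(i)+D_l(i)\bigr).\label{drift2}
\end{gather}
\end{lemma}

\begin{proof}
Since $k\in\mathcal K$ and $A_k$ is small, item~2 of Lemma~\ref{flat} shows that $\partial\Pi_k(0)$ meets $\B(\frac12)$. So $|t_k(0)|\leq\frac12$.

Suppose that $|t_k(j)|\leq2^j$ for some $j<i$. In $\B(2^{j+1})$, the half-spaces $\Pi_k(j)$ and $\Pi_k(j+1)$ differ by a volume of at most $C8^j\sqrt{\ba_k(j)}$, and $\ba_k(j)$ is small. Hence
\[
|n_k(j+1)-n_k(j)|+2^{-j}|t_k(j+1)-t_k(j)|\leq C\sqrt{\ba_k(j)}.
\]
Induction on $j$ gives (\ref{drift1}). By (\ref{Dbound}), the condition $|t_k(j)|\leq2^j$ is preserved at each step.

For (\ref{drift2}), we may assume that $E_l\subset E_k$. Then $\Pi_l(i)-\Pi_k(i)$ has volume at most $C8^i(D_k(i)+D_l(i))$ in $\B(2^{i+1})$. On the other hand, this volume is at least
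\[
c\,8^i|n_k(i)-n_l(i)|-C4^i\bigl(|t_k(i)|+|t_l(i)|\bigr).
\]
Now use (\ref{drift1}).
\end{proof}

Apply (\ref{drift2}) with $i=m=m_0$, and then use (\ref{drift1}) and (\ref{Dbound}). It follows that all the vectors $n_k(i)$ in Lemma~\ref{drift}, for all $m\geq m_0$, lie within $C2^{-m_0/4}$ of a single unit vector $n_*$. By (\ref{reduction}) and the Cauchy-Schwarz inequality,
\[
|\mathcal N-\mathcal An_*|^2\leq\mathcal A\bigl(C(m_0)+C2^{-m_0/2}\mathcal A\bigr).
\]
We now fix $m_0$ so large that, for large $\mathcal A$, the right side is at most $(\mathcal A/20)^2$. Then $|e\cdot n_*|\leq\frac1{10}$. Taking $m_0$ large enough also ensures that
\begin{equation}\label{transverse}
|e\cdot n_k(i)|\leq\tfrac12\qquad\text{for }k\in\mathcal F_m,\ i\leq3m/2.
\end{equation}

The next lemma is the main point. At large scales, the levels in $\mathcal F_m$ lie close to a thin slab, so they can share only a small part of $H$.

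\begin{lemma}\label{slab}
For $m\geq m_0$ we have $\sum_{k\in\mathcal F_m}\ba_k(m)\leq C2^{-m/2}$.
\end{lemma}

\begin{proof}
Let $k_1$ and $k_2$ be the least and the greatest elements of $\mathcal F_m$, and let $m\leq i\leq3m/2$. Take traces on $H$ from the side to which $\nu_H$ points. Then $\bigcup_{k_1\leq k<k_2}H_k$ is the trace of $E_{k_1}$ minus the trace of $E_{k_2}$.

By (\ref{transverse}), (\ref{Dbound}) and item~3 of Lemma~\ref{flat}, in $\B(2^i)$ these traces agree with $\Pi_{k_1}(i)$ and $\Pi_{k_2}(i)$ up to an area of $C4^i2^{i/2-m}$. By Lemma~\ref{drift}, in this ball the two half-spaces differ only within a slab of width $C2^i(2^{-i}+2^{i/2-m})$. This slab is uniformly transverse to $H$, again by (\ref{transverse}). Finally, $a_{k_2}(i)\leq2^{i-2m}\leq2^{i/2-m}$. Therefore
\[
\sum_{k\in\mathcal F_m}a_k(i)\leq C\bigl(2^{-i}+2^{i/2-m}\bigr)\qquad(m\leq i\leq3m/2).
\]
For $i>3m/2$ we use the bound $2\pi p$ from (\ref{sums}). Multiply by $2^{m-i}$ and sum over $i\geq m$.
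\end{proof}

We now assign a scale to each level. Let $m_*$ be the largest integer with $4\pi p\,4^{m_*}\leq N/2$. Since $N$ is large, $m_*\geq m_0$. By (\ref{count}), $\#\mathcal F_{m_*}\geq N/2$. For $k\in\mathcal F_{m_0}$, put
\[
m_k=\max\{m\leq m_*:k\in\mathcal F_m\},\qquad D_k=D_k(m_k).
\]
Then $4^{-m_k}\leq4A_k+C/N$, and so $\sum_k4^{-m_k}\leq C$. The Cauchy-Schwarz inequality gives
\[
\sum_kD_k^2\leq C\sum_{j\geq0}(j+1)^2\sum_{k:\,m_k\geq j}\ba_k(j)\leq C,
\]
where we used (\ref{sums}) for $j<m_0$ and Lemma~\ref{slab} for $j\geq m_0$.

In particular, some $l\in\mathcal F_{m_*}$ has $D_l^2\leq C/N$. For each $k\in\mathcal F_{m_0}$, Lemma~\ref{drift} with $i=m=m_k$ yields
\[
|n_k(0)-n_l(0)|\leq C\bigl(2^{-m_k}+D_k+D_l\bigr).
\]
The sum over $k$ of the squares of the right side is bounded. Item~1 now follows from (\ref{reduction}) with $n=n_l(0)$.

\subsection{The sign of $\nu_3$.}

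\begin{proposition}\label{sign}
Either $\Sigma$ lies in a vertical plane, or $\nu_3$ has no zeros in $\Sigma^\circ$.
\end{proposition}

\begin{proof}
Apply item~1 to the balls $\B(4^j)$. After possibly reversing the orientation of $\Sigma$, infinitely many of the resulting vectors $n$ have nonnegative third coordinate. Put $u=\max\{-\nu_3,0\}$. For the corresponding radii $R$ we have $u\leq|\nu-n|$, and hence
\begin{equation}\label{growth}
\int_{\Sigma\cap\B(R)}u^2\leq CR^2 .
\end{equation}

The rest is a standard cutoff argument. Let $Q$ be the second variation form of $\Sigma$. It is nonnegative on compactly supported Lipschitz functions that vanish on $\partial\Sigma$. The Jacobi function $\nu_3$ vanishes on $\partial\Sigma$, so
\[
Q(u\varphi,u\varphi)=\int_\Sigma u^2|\nabla\varphi|^2
\]
for every compactly supported Lipschitz function $\varphi$.

Fix $f\in C_c^\infty(\Sigma^\circ)$. Choose $J$ radii $R$ that satisfy (\ref{growth}) and for which $\B(R/2)$ contains the support of $f$. Let $\varphi$ be the average of the $J$ linear cutoffs between $\B(R/2)$ and $\B(R)$. Their gradients have disjoint supports, so $Q(u\varphi,u\varphi)\leq C/J$. Therefore
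\[
Q(u,f)^2=Q(u\varphi,f)^2\leq CJ^{-1}Q(f,f).
\]
Letting $J\to\infty$ shows that $u$ is a Jacobi function. By the strong maximum principle, $\nu_3$ is positive, negative or identically zero in $\Sigma^\circ$. In the last case the Gauss map is not open, so it is constant.
\end{proof}

\subsection{The distance between consecutive levels.}\label{gap}

From now on we assume that $\nu_3>0$ in $\Sigma^\circ$. The intersection number with $\Sigma^\circ$ is a homomorphism $\mu\colon H_1(U\times\R)\to\Z$, and it takes the values $\pm1$ on small loops around the lines. Let $\wt U$ be the associated cover.

On $\wt U\times\R$ there is an integer-valued function $V$ that is locally constant off the preimage of $\Sigma^\circ$ and increases by one across it in the direction $\nu$. Choose the generator $T$ of the deck group so that $V(Ty,z)=V(y,z)-1$. Since $\nu_3>0$, the function $V$ is nondecreasing on vertical lines. Define
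\[
h(y)=\inf\{z:V(y,z)\geq0\}\in[-\infty,\infty].
\]

Since $\Sigma$ is properly embedded, $h$ is continuous as a map into $[-\infty,\infty]$. It is a smooth solution of the minimal surface equation where it is finite, and its graph projects bijectively onto $\Sigma^\circ$. Put $h_0=h$ and $h_1=h\circ T\geq h_0$. Let $\Omega$ be the open set on which both are finite. On $\Omega$ the function $w=h_1-h_0$ is positive.

\begin{lemma}\label{constant}
The function $w$ is locally constant on $\Omega$.
\end{lemma}

\begin{proof}
We adapt the flux comparison of Collin and Krust~\cite{ck}. For $j=0,1$, put $J_j=\sqrt{1+|\nabla h_j|^2}$ and $W_j=\nabla h_j/J_j$, and let $N_j=(-W_j,1/J_j)$ be the unit normal. A direct computation gives
\[
(W_0-W_1)\cdot\nabla h_0=\tfrac12J_0|N_1-N_0|^2+J_1^{-1}-J_0^{-1}.
\]
Adding the identity with the indices exchanged, we get
\[
\mathcal E:=(W_1-W_0)\cdot\nabla w=\tfrac12(J_0+J_1)|N_1-N_0|^2 .
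\]
In particular,
\[
|W_1-W_0|^2\leq\mathcal E\leq2(J_0+J_1),\qquad|(W_1-W_0)\cdot\nabla h_0|\leq\mathcal E+1 .
\]

Fix $M>0$ and a compactly supported Lipschitz function $\varphi$ on $\wt U$. For $Z\geq1$, put
\[
G(Z)=\int_{\Omega\cap\{|h_0|<Z\}}\varphi^2(M-w)_+\,\mathcal E .
\]
Consider a small ball in $\wt U\times\R$. There the graph of $h_j$ is a piece of $\Sigma$ that bounds a subset of the ball, so its area is at most that of the boundary sphere. Covering by $O(Z)$ balls of a fixed radius shows that $G(Z)=O(Z)$.

Let $\chi\colon\R\to[0,1]$ equal $1$ on $[-1,1]$ and $0$ outside $[-2,2]$, with $|\chi'|\leq1$. The function
\[
\varphi^2(M-w)_+^2\,\chi(h_0/Z)
\]
has compact support in $\Omega$. Use it to test the equation $\operatorname{div}(W_1-W_0)=0$. By the inequalities above and Young's inequality,
\[
G(Z)\leq M^3\int_{\wt U}|\nabla\varphi|^2+\frac MZ\Bigl(G(2Z)+M\int_{\wt U}\varphi^2\Bigr).
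\]
Since $G(Z)=O(Z)$, the right side is bounded, and so $G$ is bounded. Letting $Z\to\infty$, we obtain
\[
\int_\Omega\varphi^2(M-w)_+\,\mathcal E\leq M^3\int_{\wt U}|\nabla\varphi|^2 .
\]
By Lemma~\ref{recurrent}, $\mathcal E=0$ wherever $w<M$. As $M$ is arbitrary, $N_0=N_1$ on $\Omega$.
\end{proof}

We can now finish the proof of Theorem~\ref{structure}. If $\Omega$ is empty, no vertical line meets $\Sigma^\circ$ twice, and item~3 holds.

Otherwise $w$ equals a constant $\tau>0$ on some open set. By unique continuation, $\Sigma$ is invariant under the translation by $(0,0,\tau)$. The difference $V(y,z+\tau)-V(y,z)$ is then constant, and that open set shows that it equals one. Hence $h\circ T=h+\tau$ everywhere.

The projection of $\Sigma^\circ$ is open in $U$. It is also closed in $U$, by properness and periodicity, so it is all of $U$. The set where $h$ is finite is invariant under $T$, so it is all of $\wt U$. Thus item~4 holds. Items 2, 3 and 4 are clearly mutually exclusive.\qed

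\section{Applications.}\label{appl}

\subsection{Surfaces bounded by one line.}

We now prove Theorem~\ref{main}. The half-plane is area-minimizing, and so is half of the Enneper surface, by~\cite{wh}. The surfaces $\Sigma_b$ are area-minimizing by Lemma~\ref{calibration} and Proposition~\ref{examples}.

Conversely, let $\Sigma$ be area-minimizing and bounded by the $x_3$-axis $L$. Item~2 of Theorem~\ref{structure} gives a half-plane. The next two lemmas treat items 3 and 4.

\begin{lemma}
If $\Sigma^\circ$ is the graph of a function $h$ over a domain $U_0\subset\R^2-\{0\}$, then $\Sigma$ is half of the Enneper surface.
\end{lemma}

\begin{proof}
We first describe $\partial U_0$, in the manner of Jenkins and Serrin~\cite{js}. Let $q\in\partial U_0-\{0\}$, and take $x_j\in U_0$ with $x_j\to q$. By properness, $|h(x_j)|\to\infty$.

Translate $\Sigma$ vertically so that the point over $x_j$ has height zero. By the curvature estimate for stable surfaces~\cite{sc}, these pointed surfaces subconverge to a minimal surface through $(q,0)$ that is complete away from $L$. On this limit we may assume that $\nu_3\geq0$. At $(q,0)$ we have $\nu_3=0$, since otherwise $q\in U_0$. By the maximum principle, the limit lies in a vertical plane.

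The projection of the limit therefore contains a set $\ell_q\ni q$ that is either a ray from the origin or a line missing the origin. Every point of $\ell_q$ is a limit of points at which $|h|\to\infty$. So $\ell_q$ is disjoint from $U_0$.

We claim that $U_0$ misses some ray from the origin. If not, every $\ell_q$ is a line, and $U_0$ lies in an open half-plane bounded by it. Let $K$ be the interior of the intersection of these half-planes. Then $U_0$ is open and closed in $K-\{0\}$, so $U_0=K-\{0\}$. Since $\Sigma^\circ$ lifts to $\wt U\times\R$, no loop in $U_0$ surrounds the origin. Thus $0\notin K$. The convex set $K$ then misses a ray from the origin, which is a contradiction.

In Section~\ref{levels}, take $H$ to be the half-plane over such a ray. The connected surface $\Sigma^\circ$ is disjoint from $H$, so it consists of a single level. By (\ref{deviation}), it has quadratic area growth. Theorem~\ref{perez} completes the proof.
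\end{proof}

\begin{lemma}
If $\Sigma$ is a half parking garage, then it is similar to some $\Sigma_b$.
\end{lemma}

\begin{proof}
The quotient $S$ of $\Sigma$ by the translation $(0,0,\tau)$ is a complete annulus with one boundary circle. Its interior projects diffeomorphically onto $\R^2-\{0\}$.

Orient $S$ so that its Gauss map $g$ satisfies $|g|<1$ in the interior, and let $\phi=dx_3+i\,dx_3^*$ be its height differential. The holomorphic form $\phi/g$ has no zeros, and $|\phi/g|$ is comparable to the induced metric, which is complete. By Osserman's lemmas on complete metrics of this form \cite[\S9]{os}, $S$ is conformally $\{0<|q|\leq1\}$, and $\phi/g$ has at most a pole at $q=0$. The bounded function $g$ extends across $0$ and has modulus one on the unit circle. So it is a finite Blaschke product.

Along $\partial S$, the normal and the conormal are horizontal and perpendicular to each other. The conormal winds once around $L$, because the interior of $S$ projects diffeomorphically onto the punctured plane. Hence $g$ has degree one. After rotating the disk and rotating $\Sigma$ about $L$,
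\[
g=\frac{q-c}{1-cq},\qquad0\leq c<1 .
\]

Since the conormal is horizontal, $\phi$ is real along the unit circle, and it extends by reflection to a rational form. Its only zeros in $\C-\{0\}$ are simple zeros at $c$ and $1/c$, and there are none if $c=0$. The form $(q-c)(1-cq)\,dq/(iq^2)$ has the same properties. The quotient of the two forms is a monomial that is real on the unit circle, so it is a real constant.

Write $q=e^{iz}$ with $z=s+it$, and put $b=2c/(1+c^2)$ and $\beta=\sqrt{1-b^2}$. Up to a real factor, the three Weierstrass forms are
\[
\tfrac12(g^{-1}-g)\phi=-i\beta\sin z\,dz,\qquad
\tfrac i2(g^{-1}+g)\phi=i(\cos z-b)\,dz,\qquad
\phi=(1-b\cos z)\,dz .
\]
The real parts of their primitives give (\ref{thomsen}), rotated by a right angle about $L$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\subsection{Stable surfaces.}

An area-minimizing surface is stable. For $b>0$, the surface $\Sigma_b$ is nonflat and periodic, and it is not similar to $\Sigma_0$. This gives the following counterexamples.

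\begin{corollary}
There is a one-parameter family of complete, properly embedded, stable minimal disks bounded by a straight line, none of which is a half-plane, half of the Enneper surface or half of a helicoid.
\end{corollary}

\begin{remark}
We do not prove that the list in Theorem~\ref{main} is complete among all stable embedded surfaces bounded by a line. Our proof of item~1 of Theorem~\ref{structure} depends on (\ref{deviation}), which uses minimization of area and not only stability.
\end{remark}

\end{document}
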